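\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cX}{\mathcal X}\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
\newcommand{\sV}{\mathsf V}\newcommand{\sH}{\mathsf H}\newcommand{\sD}{\mathsf D}
\newcommand{\la}{\lambda}\newcommand{\al}{\alpha}\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}\newcommand{\vp}{\varphi}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\prf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{Conifold Toric Degenerations of Flag Manifolds of Arbitrary Type}
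\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every flag manifold $G/P$, of any Lie type, degenerates to a
terminal toric Fano variety whose singular locus is a union of conifold strata
of codimension $3$. If $G$ has no factor of type $E$, this variety is Gorenstein
and has a small projective crepant desingularization. For the classical groups
and $G_2$ it also has the same Picard group as $G/P$. This extends the theorem
proved for $SL_n$ by Batyrev, Ciocan-Fontanine, Kim and van Straten.
\end{abstract}

\tableofcontents

\section{Introduction}

Toric mirror constructions can be applied to a non-toric Fano manifold once it
has been degenerated to a toric variety with mild singularities. Batyrev,
Ciocan-Fontanine, Kim and van Straten \cite{BCKS} did this for the partial flag
manifolds of $SL_n$. They proved that the toric limit of Gonciulea and Lakshmibai
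is a Gorenstein Fano variety, that it has a small crepant desingularization, and
that its singular locus consists of conifold strata of codimension $3$. Batyrev
\cite{B} calls a degeneration {\em small} if the limit is a terminal Gorenstein
toric Fano variety and the Picard group does not change. Small desingularizations
and terminal singularities are also the hypotheses under which mirror Laurent
polynomials are identified in \cite{NNU,GM}.

For other groups, Caldero \cite{C} and Alexeev and Brion \cite{AB} constructed
$\Q$-Gorenstein toric Fano limits of all $G/P$. Gorenstein limits for the
classical groups and $G_2$ were found by Fujita \cite{F} and Steinert \cite{St}.
These results do not exclude singularities in codimension $2$. The finer
statements are known when the limit comes from an order polytope, as it does for
minuscule $G/P$: see \cite{BL} for the singular locus and \cite{M,RW} for small
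desingularizations. The same methods apply to the symplectic groups. Small
desingularizations of further limits in type $A$ are constructed in \cite{CKLP}.

Here we prove the theorem on the singular locus for {\em every semisimple group
and every parabolic subgroup}: $G/P$ degenerates to a terminal toric Fano variety
which is singular exactly along conifold strata of codimension $3$. In types
$A$, $B$, $C$, $D$, $G_2$ and $F_4$ our limit is Gorenstein and has a small
projective crepant desingularization. In types $A$, $B$, $C$, $D$ and $G_2$ the
degeneration is small in the sense of Batyrev. The precise statement is Theorem
\ref{main}. We do not obtain the Gorenstein property or a small desingularization
in type $E$, nor the equality of Picard groups in types $E$ and $F_4$.

Section 2 shows that the statement about the singular locus follows from
terminality, and gives a criterion for small desingularizations. Section 3 treats
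type $D$ by resolving a Nakashima--Zelevinsky cone, whose facets are indexed by
edges and paths in a triangular diagram. In Section 4 we pass to $B_n$, $G_2$ and
$F_4$ through the subgroups $D_n$, $A_2$ and $B_4$. Section 5 proves terminality
in type $E$ for a suitable string polytope. The results are assembled in
Section 6.

\section{Toric varieties associated with flag manifolds}

\subsection{Models}

We work over $\C$. Until Section 6 the group $G$ is simple and simply connected.
Its simple roots $\al_i$ and fundamental weights $\om_i$ are numbered as in
Bourbaki, the $e_i$ are the raising operators, and we write $\la=\sum\la_i\om_i$.
Let $R=\bigoplus V_\la$ be the sum of the irreducible modules with the Cartan
product. This is the Cox ring of the complete flag manifold, so it is factorial
and the nonzero elements of $V_{\om_i}$ are prime. For a nonempty set $J$ of nodes
put $F_J={\rm Proj}\bigoplus_nV_{n\la}$, where $\la$ is dominant with support $J$.
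Every $G/P$ has this form. Let $\kappa$ be the weight of the anticanonical bundle
of $F_J$.

\begin{definition}{\rm
A {\bf model} for $G$ consists of a lattice $M$, a homomorphism $\la$ from $M$ to
the weight lattice, a pointed rational polyhedral cone $C$ spanning $M_\R$, and a
valuation on the homogeneous elements of $R$ with values in $M$, for some total
order on $M$. The valuation must have one-dimensional leaves and must map
$V_\mu\setminus0$ onto the set of lattice points of $C$ of weight $\mu$, for every
$\mu$. The model is {\bf split} if $C\cap M$ is generated by elements whose
weights are fundamental.}
\end{definition}

Let $C_J$ be the face of $C$ on which $\la_i=0$ for $i\notin J$. Every face carries
the lattice of integral points in its span. Let $Q_J\subset C_J$ be the polytope
of points of weight $\kappa$, and let $Y_J$ be the toric variety of its normal fan.
The Rees construction \cite{C,An} gives a flat family of graded algebras over
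$\A^1$, trivial away from $0$, which degenerates
$\bigoplus_{{\rm supp}\,\la\subset J}V_\la$ to the semigroup algebra of $C_J$.
Taking Proj along the multiples of $\kappa$, we get a flat projective morphism
\begin{equation}\label{family}
\rho:\cX\longrightarrow\A^1,\qquad\rho^{-1}(0)=Y_J,\qquad
\rho^{-1}(\A^1\setminus0)=F_J\times(\A^1\setminus0).
\end{equation}
The following fact is essentially in \cite{AB,St}.

\begin{lemma}\label{fano}
$Y_J$ is a $\Q$-Gorenstein Fano variety. There is a point $o\in Q_J$ such that
$\psi(v):=v(o)-\min_{Q_J}v$ equals $1$ for every primitive inner facet normal $v$.
\end{lemma}
\prf For sufficiently divisible $e$, consider the line bundle
$\om_\rho^{\otimes e}\otimes\mathcal O(e)$ on the smooth locus of $\rho$. It is
trivial off the special fibre. That fibre is an irreducible principal divisor, so
the bundle is trivial. Hence $-K_{Y_J}$ is $\Q$-linearly equivalent to the ample
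divisor of $Q_J$, which is the assertion.\qed

Thus $Y_J$ is terminal if and only if the primitive facet normals are the only
nonzero integral $v$ with $\psi(v)\le1$.

\subsection{Singular locus}

We use a theorem of Altmann \cite[Cor.~6.5(1)]{A}: a $\Q$-Gorenstein affine toric
variety which is smooth in codimension $2$ and $\Q$-factorial in codimension $3$
has no nontrivial infinitesimal deformations.

\begin{theorem}\label{sing}
If $Y_J$ is terminal, then every component of its singular locus is an orbit
closure of codimension $3$, and transversally to its general point $Y_J$ has an
ordinary double point.
\end{theorem}
\prf The components correspond to the minimal non-smooth cones $\sigma$, and
$\dim\sigma\ge3$ by terminality. Suppose that $\sigma$ is simplicial or that
$\dim\sigma\ge4$. By Altmann's theorem, (\ref{family}) induces the trivial
deformation of the affine chart of $\sigma$ over every $\C[t]/t^n$. Then the
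singular scheme of $\rho$ is flat over $\A^1$ along this chart. This is impossible,
because $F_J$ is smooth.

So $\sigma$ is a three-dimensional cone with at least four generators. They are the
vertices of a polygon without other lattice points, that is, of a unit square,
lying at some lattice height $e\ge1$. The section of $\sigma$ at height $e-1$ is a
square of side $(e-1)/e$ with vertices in $\frac1e\Z^2$, so it contains a lattice
point. Terminality forces $e=1$, and $\sigma$ defines the singularity $xy=zw$.\qed

\subsection{Small desingularizations}

The {\em facet forms} of a cone are the primitive generators of the rays of its
dual cone. Given a finite set $A$ of integral linear forms, a {\em representation}
of a form $\vp$ is a vector $c\in\R^A_{\ge0}$ with $\vp=\sum c(v)v$. A {\em cost}
is a linear function on $\R^A$.

\begin{definition}{\rm
A cone $C$, with set of facet forms $A$, is {\bf resolvable} if there is a cost
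for which every integral $\vp\in C^\vee$ has a unique cheapest representation, and
this representation is integral.}
\end{definition}

We may also minimize several costs one after another. Such a sequence can be
replaced by a single cost, since $A$ has finitely many circuits. For any $A$, if
cheapest representations exist and are unique, their supports form a regular
triangulation of the cone spanned by $A$. It is unimodular exactly when the
cheapest representations of integral forms are integral (see \cite[Ch.~8]{S}).

\begin{lemma}\label{network}
A cone given by inequalities $x_i\ge x_j$ and $x_i\ge0$ is resolvable. So is the
cone of nonnegative circulations in a directed graph, and so are all faces of
these cones.
\end{lemma}
\prf The faces are cones of the same two kinds. The representations of an integral
form by the defining forms are flows with prescribed divergence in the first case,
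and potentials subject to difference constraints in the second. They form an
integral polytope, by total unimodularity. Those which use only facet forms make up
a face of this polytope. So any generic cost will do.\qed

\begin{example}\label{AC}{\rm
In types $A$ and $C$ the ordinary and the symplectic Gelfand--Tsetlin patterns
give a model \cite{L,K}. Its cone is of the first kind in \ref{network}. Every
pattern is a sum of patterns with entries $0$ and $1$, and these have fundamental
weights. So the model is split and all $C_J$ are resolvable.}
\end{example}

The next construction is known for polytopes as a {\em chimney} \cite{HPPS}.

\begin{lemma}\label{chimney}
Let $C$ be resolvable and let $\mu\in C^\vee$ be primitive. Then
$\{(x,t):x\in C,\ 0\le t\le\mu(x)\}$ is resolvable, and so is $C\times\R_{\ge0}$.
\end{lemma}
\prf The facet forms of the first cone are $t$, $\mu-t$, and those of $C$ other
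than $\mu$. Let $\vp$ be integral, and let $e=c(t)-c(\mu-t)$ be its coefficient of
$t$. By symmetry we discuss only $e\ge0$. If $\mu$ is not a facet form of $C$, first
minimize $c(t)+c(\mu-t)$. This gives $c(t)=e$ and $c(\mu-t)=0$. Then use the cost
of $C$. If $\mu$ is a facet form, give each of $t$ and $\mu-t$ half the cost of
$\mu$. The representations of $\vp$ correspond to those of $\vp-et$ on $C$ by
$c(\mu)=c(\mu-t)$, and the costs differ by a constant. The last assertion is
clear.\qed

\begin{proposition}\label{small}
Suppose that $C_J$ is resolvable and that

{\rm(a)} each facet of $C_J$ has a point of weight $\om_i$ for every $i\in J$;

{\rm(b)} the weights of the lattice points of any face of $C_J$ generate a
saturated sublattice of the weight lattice.

\noindent Then $Y_J$ has a small projective toric desingularization, and it is
Gorenstein and terminal. Conditions {\rm(a)} and {\rm(b)} hold for split models.
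\end{proposition}
\prf Let $M'$ be the kernel of $\la$ on the lattice of $C_J$. By (a), the facet
forms of $C_J$ restrict on $M'$ to the facet normals of $Q_J$. A representation of
an integral form $\vp$ on $M'$ by these normals consists of an extension
$\tilde\vp\in C_J^\vee$ of $\vp$ and a representation of $\tilde\vp$.

First minimize the value of $\tilde\vp$ at $o$. By linear programming duality,
$\tilde\vp$ then vanishes somewhere on $Q_J$, so the normals which are used lie in
one cone of the normal fan. Next minimize the values of $\tilde\vp$ at fixed points
of $C_J$ of weights $\om_i$, $i\in J$. This selects a vertex of the polyhedron of
nonnegative extensions. Hence the weights of the face $\{\tilde\vp=0\}$ span
$\R^J$. By (b), the lattice points of this face together with $M'$ generate the
lattice of $C_J$, so $\tilde\vp$ is integral. Finally use the cost of $C_J$.

We obtain a regular unimodular refinement of the fan of $Y_J$ with no new rays,
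that is, a small projective desingularization. The function $\psi$ is linear on its
cones and equals $1$ on their generators. So $Y_J$ is Gorenstein and terminal.

For a split model (b) is clear. A facet with no point of weight $\om_i$ would lie
in $C_{J\setminus i}$, whose codimension is
$1+\dim F_J-\dim F_{J\setminus i}\ge2$.\qed

\subsection{Strings}\label{strings}

In a word $(i_1,\dots,i_N)$ we call $i_k$ the {\em colour} of the position $k$. We
write $k^+$ and $k^-$ for the next and the previous position of the same colour.
For $a\in\R^N$ put
$$\sigma_k=a_k+\sum_{l>k}\langle\al_{i_l},\al_{i_k}^\vee\rangle a_l,\qquad
g_k=\la_{i_k}-\sigma_k,\qquad y_k=\sigma_k-\sigma_{k^+},$$
where $\sigma_{k^+}=0$ if $k^+$ does not exist. The {\em string} of $v\ne0$ is the
lexicographically largest $a$ with $e_{i_N}^{a_N}\cdots e_{i_1}^{a_1}v\ne0$. Since
the $e_i$ are locally nilpotent derivations of $R$, this is a valuation.

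Now let the word be a reduced word for the longest element $w_0$. Let $\tilde f_i$
add $1$ to $a_k$, where $k$ is the first position of colour $i$ at which $\sigma_k$
is maximal. Let $\cB\subset\Z^N$ be the set generated from $0$ by these operators.
To define $\cB(\la)$, put in front of the word a {\em virtual} position of each
colour $i$, with $\sigma=-\langle\la-\sum a_l\al_{i_l},\al_i^\vee\rangle$, and
forbid $\tilde f_i$ whenever the first maximum is virtual. We use two known facts.
\begin{itemize}
\item[(S)] The string valuation has one-dimensional leaves, and its values on
$V_\la$ are the $a\in\cB$ with all $g_k\ge0$ \cite{L,K}.
\item[(NZ)] There is a valuation on $R$ with one-dimensional leaves whose set of
values on $V_\la$ is $\cB(\la)$ \cite{N,FN}.
\end{itemize}
These sets can be computed by the method of Nakashima and Zelevinsky \cite{NZ,N}.

\begin{lemma}\label{closed}
Let $\cH$ be a set of integral linear forms in $(a,\la)$ in which each $a_k$ has
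coefficient $0$ or $\pm1$. Assume that for dominant $\la$ the inequalities
$\cH\ge0$ hold at $a=0$ and imply $a\ge0$. Assume also that
$h-y_k\in\cH\cup\{0\}$ whenever $h\in\cH$ contains $+a_k$, and that
$h+y_{k^-}\in\cH\cup\{0\}$ whenever $h$ contains $-a_k$.

{\rm(i)} If neither $\la$ nor a virtual position occurs here, then $\cB$ is the set
of integral solutions of $\cH\ge0$.

{\rm(ii)} If $-y_k\in\cH$ for every virtual $k$, then $\cB(\la)$ is the set of
integral solutions, and $\cB(\la+\mu)=\cB(\la)+\cB(\mu)$.
\end{lemma}
\prf If $a$ is a solution with $y_{k^-}<0$, then $h\ge1$ for all $h$ containing
$-a_k$, so $a_k$ may be increased by $1$. Hence the $\tilde f_i$ preserve the
solutions. Conversely, a solution $a\ne0$ has $\sigma>0$ at its last nonzero entry,
say of colour $i$. Let $k$ be the last position of colour $i$ at which $\sigma$ is
maximal; in case (ii) it is not virtual. Then $y_k>0$, so decreasing $a_k$ by $1$
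gives a solution $a'$, and $a=\tilde f_ia'$.

Finally, let $a=a'+a''\in\cB(\la)+\cB(\mu)$, and let $\tilde f_i$ act on $a$ at $k$.
Then $y_{k^-}<0$ on one of the summands, and we may increase that summand. This
proves $\cB(\la+\mu)\subset\cB(\la)+\cB(\mu)$. The other inclusion follows from
linearity.\qed

\section{The groups $D_n$}

\subsection{The cone}

Let $n\ge4$, and denote the nodes $n-1$ and $n$ by the signs $+$ and $-$. We use
the reduced word $(1,2,\dots,n)^{n-1}$. Let $x_{j;i}$ be the coordinate at the
$j$-th position of colour $i$, and put $x_{j;0}=0$. Put $r_j^\pm=x_{j;\pm}$ for odd
$j$ and $r_j^\pm=x_{j;\mp}$ for even $j$. We form an array with rows
$1\le j\le n-1$, numbered downwards, and columns $j-n+1\le b\le j$:
$$z_{j,b}=x_{j;\,b-j+n-1}+\sum_{n-1+b\le i\le n-2}\la_i\quad(b<j),\qquad
z_{j,j}=r_j^++r_j^-.$$
The left end of row $j$ is $\la_j+\dots+\la_{n-2}$. Terms with row index $n$ are
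read as $0$.

\begin{definition}{\rm
For $b<j$ and $\ep=\pm$, the {\bf edge forms} are
$$\sV_{j,b}=z_{j-1,b}-z_{j,b}\ \ (j\ge2),\quad
\sH_{j,b}=z_{j,b}-z_{j,b+1}\ \ (b\ne0),\quad\sD_j^\ep=r_j^\ep-r_{j+1}^\ep.$$
A {\bf path} $\pi$ starts at $(n-1,0)$ and moves up or to the right until it reaches
a diagonal point $(j,j)$. Its two {\bf path forms} are
$$\pi^\ep=\la_\ep-r_j^\ep+\sum_x\sV_x,$$
where $x$ runs over the points which $\pi$ leaves upwards.}
\end{definition}

The following inequalities are those of Hoshino \cite{H} in other coordinates, and
the splitting is due to Fujita \cite{F}.

\begin{proposition}\label{Dcone}
The cone $C$ on which the $\la_i$, the edge forms and the path forms are
nonnegative is a split model for $D_n$.
\end{proposition}
\prf We apply (NZ) and \ref{closed}(ii). The edge inequalities imply $x\ge0$. The
forms $y$ at the positions of $z_{j,b}$ and $r_j^\ep$ are
$$z_{j,b}-z_{j,b+1}-z_{j+1,b}+z_{j+1,b+1}\qquad\hbox{and}\qquad
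r_j^\ep-z_{j+1,j}+r_{j+1}^{-\ep}.$$
Subtracting the first one moves a form $\sV$ to the right, moves a form $\sH$ down,
or replaces a corner ``up, right'' of a path by ``right, up''. Subtracting the second
one sends $\sV_{j+1,j}$ to $\sD_j^{-\ep}$, sends $\sD_j^\ep$ to $\sH_{j+1,j}$, or
replaces a last step up by a last step to the right. In the last row the result is
$0$. Every negative term of a form arises from such a move, except in the forms
$\sH_{1,b}$ with $b<0$ and for the term $-r_1^\ep$ of the path through $(1,0)$. These
exceptions are exactly the forms $-y_k$ with $k$ virtual.\qed

\subsection{The core}

Fix $J$, and let $m-1$ be the largest element of $\{0\}\cup(J\cap[1,n-2])$. Call a
sign {\em absent} if it is not in $J$. On $C_J$ the left ends of the rows $j\ge m$
vanish, hence so do all $z_{j,b}$ with $j\ge m$ and $b\le0$.

Let $\pi_0$ be the path which goes up to $(m,0)$ and then to the right. A path
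which meets row $m$ can be rerouted through $(m,0)$ and along that row without
increasing its forms. A path which does not meet row $m$ has
$\pi^\ep\ge\la_\ep-r_m^\ep=\pi_0^\ep$. So only the paths through $(m,0)$ are needed,
and we let them start there. If $\ep$ is absent, then $\la_\ep=r_m^\ep=0$.

\begin{definition}{\rm
The {\bf core} is the cone in the variables $z_{j,b}$ $(0\le b<j\le m)$,
$r_j^\pm$ $(j\le m)$ and $\la_\pm$ defined by the edge and path forms in these
variables. Here $z_{m,0}=0$, $\la_\ep=r_m^\ep=0$ for absent $\ep$, and $\sD_m^\ep$
now means $r_m^\ep$.}
\end{definition}

For $m=1$ the core is an orthant, so let $m\ge2$. Put $x_*=(m,m-1)$, and let
$\tau_b$ be the path whose only step up is at $(m,b)$. If $\ep$ is absent, then
$$\sD_m^\ep=\pi_0^\ep=0,\qquad\sV_{m,b}=\tau_b^\ep+\sD_{m-1}^\ep,\qquad
\sD_{m-1}^{-\ep}=\tau_{m-1}^\ep+\sH_{x_*}.$$
For each absent $\ep$ we discard the forms on the left of these equations. Let $A$
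be the set of the remaining forms.

\begin{lemma}\label{facets}
The core has full dimension, and $A$ is the set of its facet forms.
\end{lemma}
\prf Let $\nu$ be the number of absent signs. Define a point by giving the value $1$
to all forms $\sH$, $\sD$, $\sV_{j,0}$ and $\pi_0^\pm$ in $A$, the value $2$ to a
discarded $\sD_{m-1}^{\pm}$, and the value $1+\nu$ to $\sV_{m,0}$. At this point
$\sV_{j,b}=1$ for $j<m$ and $\sV_{m,b}=1+\nu$, so all forms in $A$ equal $1$. Thus
the core has full dimension, and a redundant $v\in A$ would be a convex combination
of other forms $u\in A$.

Define a second point as follows. Row $m$ and $r_m^\pm$ are zero. For $j<m$ put
$z_{j,b}=\nu$, and let $r_j^\ep$ be $1$ if $-\ep$ is absent and $0$ otherwise. Put
$\la_\ep=1$ for $\ep\in J$. Here the path forms in $A$ equal $1$ and the edge forms
in $A$ vanish. So each $u$ is of the same kind as $v$.

All coefficients are $0$ or $\pm1$, so $u$ contains every term of $v$. The terms of a
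path form record its corners, its last step and its sign, and these determine it.
An edge form with two or more terms is determined by them. The edge forms with one
term are $\sV_{m,0}$, $\sD_m^\ep$, $\sD_{m-1}^\ep$ for absent $\ep$, and $\sH_{x_*}$
for $\nu=2$. No other edge form in $A$ contains that term with the same sign. Hence
$u=v$, a contradiction.\qed

\begin{proposition}\label{core}
The core is resolvable.
\end{proposition}
\prf Fix an integral form $\vp$ which is nonnegative on the core. For a
representation $c$ and a point $x$ off the diagonal, let $s_x$ be the total
coefficient of the paths through $x$, and $u_x$ that of the paths which leave $x$
upwards. Put $c(v)=0$ for $v\notin A$.

\smallskip\noindent{\em Step 1: exchanges.} At $x=(j,b)$ there are three identities.
\begin{itemize}
\item $\sV_x+\sH_x=\sH_{j-1,b}+\sV_{j,b+1}$. If $b=j-1$, the right side is replaced by
$\sD_{j-1}^++\sD_{j-1}^-$.
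\item If $\pi$ leaves $x$ to the right, then $\pi^\ep+\sV_x=\tilde\pi^\ep+\sV_{x'}$.
Here $x'$ is the end of this horizontal run of $\pi$, and $\tilde\pi$ goes up at $x$
and then right until it meets $\pi$ or the diagonal. If $x'$ is diagonal, $\sV_{x'}$
is replaced by $\sD_{j-1}^\ep$.
\item If $\pi$ leaves $x$ upwards, then $\pi^\ep+\sH_x=\tilde\pi^\ep+\sH_{x'}$, with
the two directions interchanged. If $x'$ is diagonal, $\sH_{x'}$ is replaced by
$\sD_b^{-\ep}$.
\end{itemize}
If the forms on the left are in $A$, so are those on the right, except possibly in
the third identity at $x_*$. As the first cost, give $\sV_{j,b}$ and $\sH_{j,b}$ the
cost $j-b$, and all other forms the cost $0$. Each right side is cheaper than the
left side. So a cheapest representation satisfies
\begin{equation}\label{normal}
c(\sV_x)c(\sH_x)=0,\qquad c(\sV_x)(s_x-u_x)=0,\qquad c(\sH_x)u_x=0,
\end{equation}
where the last equation is claimed only for $x\ne x_*$.

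\smallskip\noindent{\em Step 2: the interior.} Put
$\delta_x=c(\sV_x)+u_x-c(\sH_x)$. By (\ref{normal}),
$$c(\sV_x)=\max(0,\delta_x-s_x)\ \hbox{ if }\sV_x\in A,\qquad
c(\sH_x)=\max(0,-\delta_x)\ \hbox{ if }x\ne x_*.$$
The coefficient of $z_{j,b}$ in $\vp$ is
$$c(\sV_{j+1,b})+u_{j+1,b}-\delta_{j,b}-c(\sH_{j,b-1}),$$
where terms outside the core are $0$. In column $0$ this is
$\delta_{j+1,0}-\delta_{j,0}$, and $\delta_{1,0}=0$. So all $\delta_{j,0}$ are integers
determined by $\vp$. At any other point, $\delta_x$ is determined by $\vp$ and the data
at the points below and to the left of $x$. These data also determine $s_x$.

If no sign is absent, $s_{m,0}$ is the sum of the coefficients of $\la_\pm$ in $\vp$.
If a sign is absent, $A$ has no form $\sV$ in row $m$, and $s_x$ is not needed in that
row. By induction on the distance from $(m,0)$, all $c(\sV_x)$, and all $c(\sH_x)$ and
$u_x$ with $x\ne x_*$, are integers determined by $\vp$. So are the $s_x$ above row
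$m$.

\smallskip\noindent{\em Step 3: the diagonal.} Let $t^\ep=c(\tau_{m-1}^\ep)$. For
$j<m$ let $n_j^\ep$ be the total coefficient of the other path forms of sign $\ep$
which end at $(j,j)$. Put $d_j^\ep=c(\sD_j^\ep)$ and $d_0^\ep=0$. Write $\equiv$ for
equality up to an integer determined by $\vp$. Step 2 gives $n_j^++n_j^-\equiv0$. The
coefficients of $r_j^\ep$, $z_{x_*}$ and $\la_\ep$ give the remaining equations:
\begin{gather*}
d_j^\ep\equiv d_{j-1}^\ep+n_j^\ep\quad(j\le m-2),\qquad
d_{m-1}^\ep\equiv d_{m-2}^\ep+n_{m-1}^\ep-t^{-\ep},\qquad
c(\sH_{x_*})\equiv t^++t^-,\\
d_m^\ep\equiv d_{m-1}^\ep+c(\pi_0^\ep)+c(\sH_{x_*}),\qquad
c(\pi_0^\ep)\equiv-t^\ep-\sum_jn_j^\ep.
\end{gather*}
For absent $\ep$ the second line and the unknowns $d_m^\ep$, $c(\pi_0^\ep)$ are
omitted, and $d_{m-1}^{-\ep}=0$ is imposed. Take as parameters
$S_j=n_1^++\dots+n_j^+$, $T=S_{m-1}+t^+$ and $T'=S_{m-1}-t^-$. Then
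\begin{gather*}
n_j^\pm\equiv\pm(S_j-S_{j-1}),\qquad d_j^\pm\equiv\pm S_j\quad(j\le m-2),\qquad
c(\sH_{x_*})\equiv T-T',\\
d_{m-1}^+\equiv T',\quad d_{m-1}^-\equiv-T,\quad c(\pi_0^-)\equiv T',\quad
c(\pi_0^+)\equiv-T,\quad d_m^\pm\equiv0.
\end{gather*}
So every constraint is an integral bound on a parameter or on a difference of two
parameters, and the solutions form an integral polytope. Each solution comes from a
representation, because a nonnegative flow in an acyclic graph is a sum of paths; the
sign is treated as one more step. The first cost is an affine function on this
polytope. Minimizing it, and then the parameters in turn, selects an integral vertex.

\smallskip\noindent{\em Step 4: the paths.} The flow carried by the paths is now fixed
and integral. Maximize the coefficients of the path forms one after another. Each
maximum is the least residual flow along the path, which is an integer.\qed

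\subsection{The faces $C_J$}

\begin{theorem}\label{D}
In the model \ref{Dcone}, every face $C_J$ is resolvable.
\end{theorem}
\prf We build $C_J$ from the core by adding one variable at a time. For
$j=m+1,\dots,n-1$ add $r_j^\pm\in[0,r_{j-1}^\pm]$, and then add
\begin{equation}\label{between}
z_{j,b}\in[z_{j,b+1},\,z_{j-1,b}]
\end{equation}
for $b=j-1,\dots,1$.

It remains to add the columns $b<0$. If $p<q$ are consecutive elements of
$\{0\}\cup(J\cap[1,n-2])$, the entries with $j>p$ and $b\le q-n+1$ form a triangle on
which $z$ is constant. Keep only its upper right entry. The inequalities between the
other entries of the triangle and their outside neighbours follow from monotonicity
along the row above it and the column to its right. The same holds for the triangle
of zeros $j\ge m$, $b\le0$. Add the remaining entries by (\ref{between}), for
$b=-1,-2,\dots$ and from the top of each column downwards. In row $1$ there is no upper
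bound.

At each step the length of the interval is nonnegative on the cone built so far. Its
two ends are sums of disjoint sets of coordinates. So the length is primitive, unless
both ends are zero, and then the new variable is zero. Now apply \ref{core} and
\ref{chimney}.\qed

\section{The groups $B_n$, $G_2$ and $F_4$}

\subsection{Gluing}

Let $K\subset G$ be a simple simply connected subgroup which contains the maximal
torus, and let $U_K\subset U$ be the maximal unipotent subgroups. The {\em branching
algebra} $R^{U_K}$ is graded by $\la$ and by the $K$-weight $\mu=\sum\mu_j\om_j'$. A
{\em branching cone} $B$ is defined like a model, for this bigraded algebra.

Filter $R$ by the highest weights of its $K$-components. The associated graded algebra
is $\bigoplus_\mu(R^{U_K})_\mu\otimes V^K_\mu$; this is the contraction of Popov
\cite{P}. Hence a branching cone $B$ and a model $C'$ for $K$ give the model
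$$C=\{(b,x)\in B\times C':\ b\hbox{ and }x\hbox{ have the same weight }\mu\}$$
for $G$. It is split if $C'$ is split and the lattice points of $B$ are generated by
those with fundamental $\la$.

\begin{proposition}\label{glue}
Assume that $C'$ is split and that all $C'_{J'}$ are resolvable. Assume that $B_J$ is
resolvable and that each $\mu_j$ is zero or primitive on it. Then $C_J$ is resolvable.
Its facet forms are the facet forms of $B_J$ other than the $\mu_j$, together with
those of $C'_{J'}$, where $J'=\{j:\mu_j\ne0\hbox{ on }B_J\}$.
\end{proposition}
\prf The cone $C_J$ is the fibre product of $B_J$ and $C'_{J'}$. By \ref{small}(a) for
$C'$, every facet of $C'_{J'}$ maps onto $\R^{J'}_{\ge0}$, so it gives a facet of
$C_J$. So does every facet of $B_J$ on which no $\mu_j$, $j\in J'$, vanishes. Each
other facet form of $B_J$ equals some $\mu_j$. Choose one such $j$ for each of them,
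and let $J_0$ be the set of these indices.

Write an integral $\vp\in C_J^\vee$ as a sum $\vp_B+\vp'$ of integral forms on the two
factors. We can arrange that, for each $j\in J'$, the minimum of $\vp'$ on the lattice
points of weight $\om'_j$ is $0$. Since $C'$ is split, $\vp'+\sum t_j\mu_j$ is
nonnegative on $C'_{J'}$ exactly when all $t_j\ge0$. A representation of $\vp$ therefore
consists of numbers $t_j\ge0$ and representations of $\vp_B-\sum t_j\mu_j$ and
$\vp'+\sum t_j\mu_j$. In particular $\vp_B\in B_J^\vee$.

Let $w(\cdot)$ denote the least cost of a form on $B_J$. Keep the costs of the facet
forms of $B_J$. Give a facet form of $C'_{J'}$ as cost its value at a point $x$ of the
span of $C'_{J'}$, chosen with $\mu_j(x)=w(\mu_j)$ for $j\in J_0$ and
$\mu_j(x)>w(\mu_j)$ otherwise. A representation of $\vp$ then costs at least
$$\vp'(x)+w\Big(\vp_B-\sum t_j\mu_j\Big)+\sum t_j\mu_j(x)\ \ge\ \vp'(x)+w(\vp_B).$$
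If only the listed forms are used, this bound is attained in exactly the following way.
We have $t_j=0$ outside $J_0$, and the $t_j$ with $j\in J_0$, together with the
coefficients of the forms of $B_J$, make up the cheapest representation of $\vp_B$.
These numbers are integers. Finally use the cost of $C'_{J'}$. The result is integral,
and it also shows that $C_J$ has no further facets.\qed

\begin{corollary}\label{Bn}
$B_n$ has a split model in which all $C_J$ are resolvable.
\end{corollary}
\prf We may assume $n\ge3$, since $B_2=C_2$. Take $K$ of type $D_n$, with the model
\ref{Dcone}, or \ref{AC} if $n=3$. By the classical interlacing rule the branching is
multiplicity free, and the pairs $(\la,\mu)$ which occur are freely generated by
$$(\om_i,\om'_{i-1})\ \ (i\le n),\qquad(\om_i,\om'_i)\ \ (i\ne n-1),\qquad
(\om_{n-1},\om'_{n-1}+\om'_n),$$
where $\om'_0=0$. So $R^{U_K}$ is a polynomial ring, $B$ is an orthant, and \ref{glue}
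applies.\qed

\subsection{The branching cones of $G_2$ and $F_4$}

In $G_2$ take $K$ of type $A_2$, with simple roots $\al_2$ and $\al_2+3\al_1$, and use
the word $(1,2,1)$. In $F_4$ take $K$ of type $B_4$, with simple roots $\al_2$, $\al_1$,
$\al_2+2\al_3$, $\al_4$ in this order, and use the word $(3,2,4,1,3,2,3,4)$. The roots of
this $B_4$ are those with even coefficient of $\al_3$. The branching rule for $G_2$ is
known (see \cite{CR}), and the semigroup of pairs $(\la,\mu)$ for $F_4$ is studied in
\cite{PR}. We need the valuations as well.

Define the following forms on strings:
$$\begin{array}{ll}
G_2:&p_1=a_1-a_2,\quad p_2=a_2-a_3,\quad p_3=a_3;\\[3pt]
F_4:&p_1=a_1-a_2,\quad p_1'=a_1-a_3,\quad p_2=a_2-a_4,\quad p_2'=a_2-a_5,\quad
p_3=a_3-a_5,\\
&p_4=a_4-a_6,\quad p_5=a_5-a_6,\quad p_6=a_6-a_7,\quad p_7=a_7-a_8,\quad p_8=a_8.
\end{array}$$
In both cases put $q_1=g_1-a_2$, and $q_k=g_k$ for $k>1$. Let $B$ be the cone of all
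$(a,\la)$ on which the forms $p$ and $q$ are nonnegative, with
$\mu=\la-\sum a_k\al_{i_k}$.

\begin{lemma}\label{inside}
On $R^{U_K}$ the string valuation has one-dimensional leaves and takes its values in
$B$.
\end{lemma}
\prf Embed $V_\la$ in $\C[U]$ by sending $v$ to the highest weight coefficient of $uv$.
This is equivariant for right translations, so it preserves strings. The character of
$\C[U]^{U_K}$ is $\prod(1-e^{-\beta})^{-1}$, over the positive roots $\beta$ outside $K$.

The same product counts the lattice points of the cone $\{p\ge0\}$, with weights
$-\sum a_k\al_{i_k}$. For $G_2$ this is clear. For $F_4$, write roots by their
coefficients. The free parameters $p_8$ and $p_7$ give the roots $1232$ and $1231$. After
subtracting $a_7$, what remains is a plane partition with rows $(a_1,a_2,a_4)$ and
$(a_3,a_5,a_6)$, whose diagonals are the colours. Its trace generating function \cite{G}
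is the product over $0010$, $0110$, $1110$, $0011$, $0111$, $1111$, as required.

These lattice points are generated by the indicator vectors of the subsets $I$ which
satisfy $p\ge0$. For each nonempty $I$, the sum $\beta_I=\sum_{k\in I}\al_{i_k}$ is a short
root. Consider the module of dimension $7$ or $26$, whose nonzero weights are the short
roots. It has a vector $v_0$ of weight zero which is fixed by $U_K$, and
$e_{i_1}v_0\ne0$. Let $x_I(u)$ be the component of $uv_0$ of weight $\beta_I$.

The string of $x_I$ is the indicator vector of $I$. Indeed, every $I\cap[1,k]$ is again
such a subset, so at a position $k\in I$ the operator $e_{i_k}$ can be applied exactly once.
At a position $k\notin I$, all elements of $I$ of colour $i_k$ have been passed, so
$e_{i_k}$ gives zero. At the end we are left with a nonzero constant.

Thus each lattice point with $p\ge0$ is the string of a monomial in the $x_I$. By the
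character count these monomials, one for each point, form a basis of $\C[U]^{U_K}$. So every
string satisfies $p\ge0$ and ends at a constant, that is, at the highest weight vector. In
particular the leaves are one-dimensional.

Let $v\in V_\la^{U_K}$ have weight $\mu$ and string $a$. After $k$ steps we have a vector of
weight $\la-\sum_{l>k}a_l\al_{i_l}$ in the kernel of $e_{i_k}$ and in the image of
$e_{i_k}^{a_k}$. The theory of $SL_2$ gives $g_k\ge0$.

Finally, let $v'$ be the image of $v$ under the reflection $s_{i_1}$. Then
$e_{i_1}^{g_1}v'$ is a nonzero multiple of $e_{i_1}^{a_1}v$, since
$g_1=a_1+\langle\mu,\al_{i_1}^\vee\rangle$. Also $e_2v'=0$, since $s_{i_1}\al_2$ is a positive
root of $K$. As $({\rm ad}\,e_2)^2e_{i_1}=0$, we get $e_2^{g_1+1}e_{i_1}^{g_1}v'=0$. Hence
$a_2\le g_1$.\qed

\begin{proposition}\label{branch}
In both cases $B$ is a branching cone.
\end{proposition}
\prf We must show that generators of the semigroup of lattice points of $B$ occur as
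strings. We use the $p$ and $q$ as coordinates, and write a point with entries $0,1$ as the
product of its nonzero coordinates.

For $G_2$ the only relation is $p_1+q_1=q_3+p_2$. We have $\la=(p_3+q_3,\,p_2+q_2)$ and
$\mu=(q_2+p_1,\,q_2+q_1)$. The generators are $p_3$, $q_3p_1$, $q_3q_1$ of weight $\om_1$, and
$q_2$, $p_2p_1$, $p_2q_1$ of weight $\om_2$. The corresponding $K$-modules have total
dimensions $1+3+3=\dim V_{\om_1}$ and $8+3+3=\dim V_{\om_2}$. By \ref{inside}, all six occur.

For $F_4$ the relations are
\begin{equation}\label{rel}
\begin{array}{lll}
q_7+p_6=p_5+q_5,\quad&p_5+q_6=p_2+q_2,\quad&p_3+q_5=p_1+q_1,\\
q_8+p_7=p_3+q_3,&p_2'+q_2=p_4+q_6,&p_1'+q_1=p_2'+q_5,
\end{array}
\end{equation}
and the weights are
\begin{align*}
\la&=(p_4+q_4,\ p_6+q_6,\ p_7+q_7,\ p_8+q_8),\\
\mu&=(q_2+p_1,\ q_4+p_2,\ q_1+q_2,\ q_3+p_1').
\end{align*}
To decompose a solution, split its coordinates with indices $8,7,6,4$ into unit vectors. Then
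distribute the coordinates with indices $5,3,2,1$ among the summands, in this order. This is
always possible, with two provisos. If $q_2>q_6$, we first merge $q_2-q_6$ summands containing
$p_5$ with as many containing $p_4$. If $q_1>q_5$, we do the same with $q_1-q_5$ summands
containing $p_3$ and as many containing $p_2'$. We obtain the following generators, with $\mu$
in brackets.
{\small
$$\begin{array}{c|l}
\om_1&q_4\,(0100),\ \ p_4p_2'p_1'\,(0001)\\
\om_2&q_6q_2\,(1010),\ q_6p_2p_2'p_1'\,(0101),\ p_6p_5p_2\,(0100),\ p_6q_5q_1\,(0010),\
p_6q_5p_1p_1'\,(1001)\\
\om_3&p_7q_3\,(0001),\ p_7p_3p_1\,(1000),\ q_7p_5p_2\,(0100),\ q_7q_5q_1\,(0010),\
q_7q_5p_1p_1'\,(1001)\\
\om_4&p_8\,(0000),\ \ q_8q_3\,(0001),\ \ q_8p_3p_1\,(1000)\\ \hline
\om_1+\om_2&p_6p_5p_4q_2\,(1010)\\
\om_1+\om_3&q_7p_5p_4q_2\,(1010),\ \ p_7p_3p_4p_2'q_1\,(0010)\\
\om_1+\om_4&q_8p_3p_4p_2'q_1\,(0010)\\
\om_2+\om_3&p_7p_3q_6p_2p_2'q_1\,(0110)\\
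\om_2+\om_4&q_8p_3q_6p_2p_2'q_1\,(0110)
\end{array}$$}
The first fifteen occur, because the dimensions of the fundamental modules are
\begin{align*}
52&=36+16,&1274&=594+432+36+84+128,\\
273&=16+9+36+84+128,&26&=1+16+9.
\end{align*}

For the other six, let $\beta$ be a simple root of $K$. Let $v,v'\in R^{U_K}$ have different
fundamental weights $\la$, and let their weights $\mu,\mu'$ both take the value $1$ on
$\beta^\vee$. Then $v\,e_{-\beta}v'-v'e_{-\beta}v$ lies in $R^{U_K}$ and has $K$-weight
$\mu+\mu'-\beta$. It is nonzero, because the prime $v$ divides neither $v'$ nor $e_{-\beta}v$.
The pairs $(0100,0100)$, $(0001,0001)$ and $(0101,0001)$ give in this way the weights $1010$,
$0010$ and $0110$. So all six bidegrees $(\la,\mu)$ occur in $R^{U_K}$.

The table shows that five of these bidegrees contain only one lattice point of $B$. The
bidegree $(\om_2+\om_3,0110)$ contains exactly one more, namely
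$p_6p_5p_2\cdot q_7q_5q_1=p_6q_5q_1\cdot q_7p_5p_2$. The two corresponding products in $R$ are
linearly independent, by unique factorization. So both lattice points occur.\qed

\begin{theorem}\label{GF}
$G_2$ has a split model in which all $C_J$ are resolvable. $F_4$ has a model in which all
$C_J$ are resolvable and satisfy conditions {\rm(a)} and {\rm(b)} of \ref{small}.
\end{theorem}
\prf We glue $B$ to the model \ref{AC} of $A_2$ or to the model \ref{Bn} of $B_4$. Each $\mu_j$
takes only the values $0$ and $1$ on the generators, so it is zero or primitive on $B_J$. For
$G_2$ the cone $B$ is a cone of circulations, and \ref{network} and \ref{glue} finish the proof.

For $F_4$, omit $q_7$, $p_6$ and the relation containing them from (\ref{rel}). In the other five
relations each variable occurs at most once on the left and at most once on the right. So they
define a cone $B'$ of circulations in a graph with six vertices. If $\{2,3\}\subset J$, then $B_J$
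is a chimney of height $p_5+q_5$ over a face of $B'$. Otherwise it is isomorphic to a face of $B'$.
By \ref{network}, \ref{chimney} and \ref{glue}, $C_J$ is resolvable.

Each of the first four rows of the table contains two generators with disjoint supports. This
gives (a) for the facets which come from $B_J$. For the other facets it follows from (a) for
the split model of $B_4$.

Since that model is split, the lattice points of a face of $C_J$ map onto the lattice points of a
face of $B$. So it is enough to check (b) for faces of $B$. View a weight $\om_i+\om_j$ as an edge
$ij$. If the edges which occur in the face form a bipartite graph, its weights form a totally
unimodular system and (b) holds. Otherwise the face contains the generator for $12$ and the
generator for $23$ or $24$. Then it contains $q_6q_2$, of weight $\om_2$. Modulo $\om_2$ only the
edges $13$ and $14$ can remain, so (b) holds again.\qed

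\section{The groups $E_6$, $E_7$ and $E_8$}

\subsection{The string cone}

Add the nodes in the order $1,3,4,2,5,6,7,8$, stopping at the rank of $G$. This gives the chain
$$A_1\subset A_2\subset A_3\subset A_4\subset D_5\subset E_6\subset E_7\subset E_8.$$
For each term choose a shortest sequence of simple reflections which, applied from left to right,
takes the fundamental weight of the new node to an antidominant weight. Call it a {\em block}. The
blocks together form a reduced word for $w_0$. Up to $E_7$ the weights are minuscule, and these are
words of the kind studied by Littelmann \cite{L}.

For $E_8$ the weight is the highest root. We choose the block so that it passes through
$$\al_2+\al_3+\al_4+\al_5,\qquad\al_4,\qquad-\al_4,\qquad-\al_2-\al_3-\al_4-\al_5.$$
Denote its seven middle positions, and their coordinates, by $u_1,u_2,u_3,b,w_1,w_2,w_3$. Their
colours are $2,3,5,4,2,3,5$.

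\begin{definition}{\rm
Two positions are {\bf neighbours} if their colours are adjacent. A {\bf link} is a pair of
neighbours $k<p$ in one block, with no position of either colour between them. The {\bf lower
forms} are the differences $a_k-a_p$ for the links not involving $b$, the last coordinate of each
block, and, for $E_8$,
$$u_i+u_j-b,\qquad u_i-w_j,\qquad b-w_i-w_j\qquad(i\ne j).$$
The {\bf upper forms} are the $g_k$. The {\bf index} of a form is the first position occurring
in it.}
\end{definition}

\begin{proposition}\label{Econe}
The cone on which the lower and upper forms are nonnegative is a model for $G$. If a lower form
$h$ contains $+a_k$, then
\begin{equation}\label{gap}
g_k+h=g_{k^+}+h'
\end{equation}
for a lower form $h'$, unless $k^+$ does not exist. In that case $g_k+h=\la_{i_k}$.
\end{proposition}
\prf Follow the value of $\al_i^\vee$ on the weight along a block. Apart from $b$, it equals $1$
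just before a position of colour $i$, equals $-1$ just after it, and rises by $1$ at each neighbour.
Hence there are exactly two neighbours $p,p'$ between $k$ and $k^+$ if these lie in one block and
$k\ne b^-,u_i,b$. Within a block, exactly one neighbour precedes the first position of a colour,
unless that position opens the block. Exactly one follows the last position of a colour, unless
that position closes the block.

We claim that subtracting $y_k$ is a bijection from the lower forms containing $+a_k$ to those
containing $-a_{k^+}$. Inside a block $y_k=a_k-a_p-a_{p'}+a_{k^+}$, and $a_k-a_p$ goes to
$a_{p'}-a_{k^+}$. If $k$ is the last position of its colour in its block, exactly one lower form
contains $+a_k$, namely the part of $\sigma_k$ in that block. It goes to the form of the unique link
ending at $k^+$, or to $0$ if there is no $k^+$. For the remaining positions,
$$y_{b^-}=b^--\sum u_i+b,\qquad y_{u_i}=u_i-b+w_i,\qquad y_b=b-\sum w_i+b^+,$$
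and for $\{i,j,l\}=\{1,2,3\}$ the successive subtractions are
$$b^--u_l\ \mapsto\ u_i+u_j-b\ \mapsto\ u_j-w_i\ \mapsto\ b-w_i-w_j\ \mapsto\ w_l-b^+.$$
This proves the claim, and (\ref{gap}) follows because $g_{k^+}=g_k+y_k$. The first position of a
colour opens a block, so it never has a negative coefficient. The lower inequalities imply $a\ge0$.
Now \ref{closed}(i) and (S) give the model.\qed

\subsection{Terminality}

\begin{theorem}\label{E}
In the model \ref{Econe}, every $Y_J$ is terminal.
\end{theorem}
\prf Put $\la=\kappa$ and $Q=Q_J$, and regard all forms as affine functions on $Q$. Let $Q^k$ be the
polytope in the coordinates $a_k,\dots,a_N$ defined by the forms of index at least $k$. The fibres of
$Q^k\to Q^{k+1}$ are intervals. Their length is the least of the {\em gaps} $g_k+h$, where $h$ is a
lower form of index $k$. By (\ref{gap}) the gaps are nonnegative on $Q^{k+1}$, so $Q^k$ is the
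projection of $Q$.

Call $k$ {\em free} if the general fibre is not a point. If $k$ is not free, one gap vanishes
identically. Then $g_k=0$, and $a_k$ equals one of its lower bounds. So the free coordinates identify
the integral points of the affine span of $Q$ with a standard lattice.

\smallskip\noindent{\em Step 1. In a nonconstant form, the first free coordinate which occurs has
coefficient $-1$ if the form is upper and $+1$ if it is lower.} This is clear if the index $k$ is
free. If it is not, then $g_k=0$. In that case a lower form $h$ of index $k$ is constant if $k^+$ does
not exist. If $k^+$ exists, (\ref{gap}) for the vanishing gap gives $g_{k^+}=0$. Hence $h=h'$, which has
a larger index, and we conclude by induction.

\smallskip\noindent{\em Step 2. Every nonconstant form is at least $1$ at $o$.} The number of lattice
points in $nQ$ is $\chi(F_J,-nK)$. By Ehrhart reciprocity, $Q$ has $|\chi(F_J,K)|=1$ interior lattice
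point. By Step 1 and \ref{fano}, the forms which define facets equal $1$ at $o$. They are at least $1$
at the interior lattice point. Since $Q$ is bounded, the two points coincide. So $o$ is an interior
lattice point, and the claim follows.

\smallskip\noindent{\em Step 3. If a form $g$ with $g(o)=1$ defines a facet of some $Q^k$, then it
defines a facet of $Q$.} Suppose that $g$ defines a facet of $Q^{l+1}$ but not of $Q^l$. Then $l$ is
free, and a nonzero gap $g_l+h=g_{l^+}+h'$ vanishes on this facet. So $g_{l^+}$ and $h'$ are both
nonnegative multiples of $g$. By Step 1, one of them is zero and the other equals $g$. Thus
$g(o)=g_l(o)+h(o)\ge2$, a contradiction.

\smallskip\noindent{\em Step 4. For free $k$, the lower forms of index $k$ which define facets of $Q^k$
are the only integral points of their convex hull.} We first show that every coordinate other than $b$
equals $0$ or a free coordinate other than $b$. This follows by descending induction, once we have dealt
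with a non-free $u_i$ equal to $b-u_j$. In that case (\ref{gap}) at $u_i$ gives $u_j=w_i$. So $u_j$ is not
free, and (\ref{gap}) at $u_j$ gives $u_i=w_j$.

If $k$ is not one of the $u_i$, the forms in question are therefore, up to a common translation and sign,
free coordinates or $0$. For $k=b$ this follows from $b-w_i-w_j=(b-w_1-w_2-w_3)+w_l$. So they are the
vertices of a unimodular simplex. If $k=u_i$ and $b$ is free, they form two such simplices, on which the
coefficient of $b$ is $0$ and $1$. Finally, let $k=u_i$ and let $b$ be non-free, say $b=w_1+w_2$. Then
$$u_i+u_j-b=(u_i-w_l)+(u_j-w_{l'}),$$
where $\{l,l'\}=\{1,2\}$, $l\ne i$ and $l'\ne j$. If the left side has index $k$ and defines a facet, the
second summand is zero, since it does not involve $u_i$. So only forms $u_i-w_l$ occur, and we again have
a unimodular simplex.

\smallskip\noindent{\em Step 5.} Let $v\ne0$ be an integral linear form with $\psi(v)\le1$, and let $a_k$
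be the first free coordinate in it. Write $v-\min_Qv=\sum\theta_gg$ with $\theta_g\ge0$, using forms which
define facets of $Q^k$. If $g_k$ and a lower form of index $k$ both occur, we use (\ref{gap}) to trade them
for forms of larger index. All these forms vanish where $v$ is minimal, so no nonzero constant appears. In
the end the forms of index $k$ are all upper or all lower. The sum of their $\theta_g$ is then the absolute
value of the coefficient of $a_k$ in $v$, which is at least $1$.

On the other hand $\sum\theta_gg(o)=\psi(v)\le1$. By Step 2, only forms of index $k$ occur, they all equal
$1$ at $o$, and the combination is convex. So $v-\min_Qv$ is one of these forms: it is $g_k$ in the upper
case, and Step 4 applies in the lower case. By Step 3, $v$ is a primitive facet normal of $Q$.\qed

\section{The degenerations of $G/P$}

\subsection{The main theorem}

\begin{theorem}\label{main}
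Let $F=G/P$, where $G$ is a complex semisimple group and $P$ is any parabolic subgroup. There is a flat
projective morphism $\rho:\cX\to\A^1$ with $\rho^{-1}(t)\cong F$ for $t\ne0$, whose special fibre $Y$ is a
normal toric variety with the following properties.

{\rm(i)} $Y$ is a terminal Fano variety. Its singular locus is a union of orbit closures of codimension
$3$, and transversally to a general point of each of them $Y$ has an ordinary double point.

{\rm(ii)} If $G$ has no factor of type $E$, then $Y$ is Gorenstein and has a small projective crepant toric
desingularization.

{\rm(iii)} If $G$ has no factor of type $E$ or $F_4$, then the Pl\"ucker embedding of $F$ in a product of
projective spaces extends to an embedding of $\cX$ over $\A^1$, and restriction gives isomorphisms
${\rm Pic}\,F\cong{\rm Pic}\,\cX\cong{\rm Pic}\,Y$. Thus $Y$ is a small toric degeneration of $F$ in the sense
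of {\rm\cite{B}}.
\end{theorem}
\prf All the assertions pass to products, so let $G$ be simple and $F=F_J$. We take the family
(\ref{family}) for the following models.
\begin{center}
\begin{tabular}{|c|l|c|c|}\hline
type&model&result&split\\ \hline
$A_n$, $C_n$&Gelfand--Tsetlin patterns&\ref{AC}&yes\\
$D_n$&edge and path forms&\ref{D}&yes\\
$B_n$&glued from $D_n$&\ref{Bn}&yes\\
$G_2$&glued from $A_2$&\ref{GF}&yes\\
$F_4$&glued from $B_4$&\ref{GF}&\\
$E_6$, $E_7$, $E_8$&lower and upper forms&\ref{E}&\\ \hline
\end{tabular}
\end{center}
Outside type $E$, Proposition \ref{small} gives terminality and (ii), since a small desingularization is
crepant. In type $E$ terminality is Theorem \ref{E}. So (i) follows from \ref{fano} and \ref{sing}.

In case (iii) the model is split. The family of graded algebras is then generated in the degrees $\om_i$,
$i\in J$. This embeds $\cX$ in the product of the Pl\"ucker spaces over $\A^1$, so every line bundle on $F$
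extends to $\cX$. The extension is unique, because $Y$ is an irreducible principal divisor.

If a line bundle $L$ on $\cX$ is trivial on $Y$, then $L^{\otimes n}\otimes\om_\rho^{-1}$ is ample on $Y$,
and hence on $F$, for all $n\in\Z$. So $L$ is trivial. Finally, a line bundle on $Y$ extends to the family
over $\C[[t]]$, since $H^2(Y,\mathcal O_Y)=0$. After a twist by a bundle from $\cX$ the extension is trivial
on the generic fibre, and therefore it is trivial. So ${\rm Pic}\,\cX\to{\rm Pic}\,Y$ is bijective.\qed

\begin{remark}{\rm
For $G=SL_n$, parts (i) and (ii) recover Theorem 3.1.4 and Proposition 3.1.2 of \cite{BCKS}. We do not know
whether other degenerations satisfy (ii) for all flag manifolds of type $E$, or (iii) for all those of types
$E$ and $F_4$.}
\end{remark}

\end{document}
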